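\documentclass[11pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage{fullpage}
\usepackage[hidelinks]{hyperref}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cI}{\mathcal{I}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}

\title{Two-Sided Lossless Expanders with Polynomially Small Loss \\ from Elementary Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We construct explicit $d$-regular bipartite graphs, with $n$ vertices on each side, in which every set $S$ of at most $n/d^2$ vertices on either side has at least $(d-O(d^{2/3}))|S|$ unique neighbors. Thus two-sided $(1-\epsilon)$-lossless expansion is achieved with degree $O(1/\epsilon^3)$. In the construction of Hsieh, Lubotzky, Mohanty, Reiner and Zhang, the first to achieve such expansion, the degree is exponential in $1/\epsilon^2$.

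Our construction works for every constant imbalance. At the price of a polylogarithmic factor in the degree, it expands all sets up to the largest possible size, to within an absolute constant. For one-sided expansion it reaches this set size with degree $\tilde O(1/\epsilon^2)$, improving on the $\tilde O(1/\epsilon^3)$ of Capalbo, Reingold, Vadhan and Wigderson.

The proofs are self-contained and use no Ramanujan graphs or complexes. We do not reach the expansion $d-1-o(1)$ of random graphs.
\end{abstract}

\section{Introduction}\label{sec:intro}

Our subject is the vertex expansion of bipartite graphs, so we first fix the terms in which it is measured.

Let $Z$ be a \emph{$(d_1,d_2)$-regular} bipartite graph: the vertices of its left side $L$ have degree $d_1$, and those of its right side $R$ have degree $d_2$. Its \emph{imbalance} is $\beta=|R|/|L|=d_1/d_2$. We call $Z$ a \emph{left $(\delta,\alpha)$-expander} if every $S\subseteq L$ with $|S|\le\delta|L|$ has a neighborhood $\Gamma(S)$ of size at least $\alpha d_1|S|$. Right expanders are defined symmetrically, and a \emph{two-sided} expander is one that is both. We refer to $\delta$ as the \emph{cutoff}. The expander is \emph{lossless} when $\alpha=1-\epsilon$ with $\epsilon$ small.

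A \emph{unique neighbor} of $S$ is a vertex with exactly one neighbor in $S$. Every other vertex of $\Gamma(S)$ receives at least two of the edges leaving $S$, which gives the following standard fact.

\begin{fact}\label{fact:UN}
In a left $(\delta,1-\epsilon)$-expander, every $S\subseteq L$ with $|S|\le\delta|L|$ has at least $(1-2\epsilon)d_1|S|$ unique neighbors.
\end{fact}

For $\beta\le1$, random graphs are left lossless expanders with degree $d_1=O(\log(1/\epsilon\beta)/\epsilon)$ and cutoff $\Omega(\epsilon\beta/d_1)$. The question is how close an explicit construction can come to this. Throughout, the degrees are constants and the number of vertices tends to infinity.

\subsection{History: From Unique Neighbors to Lossless Expansion}

Sipser and Spielman~\cite{SS96} showed how to turn unbalanced lossless expanders into good error-correcting codes. Explicit constructions have since developed along two lines.

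\paragraph{One-sided expansion.}
Alon and Capalbo~\cite{AC02} obtained unique neighbor expanders by placing a constant-size \emph{inner} graph in each neighborhood of a large \emph{outer} graph. Asherov and Dinur~\cite{AD23} named this operation the routed product and used it to get any constant imbalance. Kopparty, Ron-Zewi and Saraf~\cite{KRS23}, whose paper is our starting point, proved that an outer graph of mild spectral expansion is enough. For every $\beta$, their theorem gives graphs in which small left sets have $\alpha d_1|S|$ unique neighbors, where $\alpha>0$ is a small constant.

One-sided lossless expanders are due to Capalbo, Reingold, Vadhan and Wigderson~\cite{CRVW02}. Golowich~\cite{Gol23} and Cohen, Roth and Ta-Shma~\cite{CRT23} later derived them from the routed product. As computed in~\cite{Gol23}, the construction of~\cite{CRVW02} has degree $O(\log^2(1/\epsilon\beta)/\epsilon^3)$ and cutoff $\Omega(\epsilon\beta/d_1)$. That of~\cite{Gol23} has the smaller degree $O(\log(1/\epsilon\beta)/\epsilon^2)$, but its cutoff is only $\tilde\Omega(\epsilon^{10}\beta^2)$.

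\paragraph{Two-sided expansion.}
Ramanujan graphs have two-sided expansion $\alpha\approx1/2$, and the eigenvalue bound alone gives nothing better~\cite{Kah95}. Hsieh, McKenzie, Mohanty and Paredes~\cite{HMMP24} introduced the tripartite line product and used it to build two-sided unique neighbor expanders. Two-sided lossless expansion was then obtained for polynomially small sets~\cite{Che24}, and for highly unbalanced graphs of growing degree~\cite{CGRZ24}. For constant degree and sets of linear size, Hsieh, Lin, Mohanty, O'Donnell and Zhang~\cite{HLMOZ25} reached $\alpha\approx3/5$ using Ramanujan simplicial complexes.

Finally, Hsieh, Lubotzky, Mohanty, Reiner and Zhang~\cite{HLMRZ25} achieved $\alpha=1-\epsilon$ for every $\epsilon>0$; see~\cite{AIRT26} for a recent variant with full-rank adjacency matrices. Their proof uses Ramanujan cubical complexes of dimension about $1/\epsilon^2$, and the degree is exponential in this dimension. It therefore does not give $\epsilon$ below the order of $1/\sqrt{\log d}$ in degree $d$. (They expect that the Hadamard code in their construction can be replaced by other balanced codes, which should lower the dimension.) We know of no earlier construction with $\epsilon$ polynomially small in $d$.

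\subsection{Our result: Lossless Expanders from Pairs of Colors}

In the next three theorems $d_1,d_2\ge3$ are arbitrary integers, $d=\min\{d_1,d_2\}$, $D=\max\{d_1,d_2\}$, and $C$ is an absolute constant. All graphs are simple.

\begin{theorem}\label{thm:main}
There is an explicit infinite family of $(d_1,d_2)$-regular two-sided $(D^{-2},\,1-Cd^{-1/3})$-expanders.
\end{theorem}

By Fact~\ref{fact:UN}, small sets on both sides have a $1-O(d^{-1/3})$ fraction of the largest possible number of unique neighbors, whatever the imbalance. If we give up a logarithmic factor in $\epsilon$, the cutoff becomes optimal up to a constant (see Section~\ref{subsec:limits}).

\begin{theorem}\label{thm:cutoff}
For every $\epsilon$ with $Cd^{-1/3}\ln D\le\epsilon<1$, there is an explicit infinite family of $(d_1,d_2)$-regular graphs that are left $(\frac{\epsilon}{Cd_2},1-\epsilon)$-expanders and right $(\frac{\epsilon}{Cd_1},1-\epsilon)$-expanders.
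\end{theorem}

For $\beta\le1$, this gives left degree $O(\log^3(1/\epsilon\beta)/\epsilon^3)$. Up to one logarithmic factor, we thus get on both sides what~\cite{CRVW02} get on one side. When one side suffices we can do better.

\begin{theorem}\label{thm:onesided}
If only left expansion is required, then Theorems~\ref{thm:main} and~\ref{thm:cutoff} hold with $d_1^{-1/2}$ in place of $d^{-1/3}$.
\end{theorem}

In particular, degree $O(\log^2(1/\epsilon\beta)/\epsilon^2)$ suffices for the cutoff $\Omega(\epsilon\beta/d_1)$. This combines the cutoff of~\cite{CRVW02} with the degree of~\cite{Gol23}, up to a logarithmic factor.

\paragraph{The idea.}
Take $d_1=d_2=d$. We color the edges with $k$ colors, each of degree about $d/k$. The edges of a given color form disjoint inner graphs of constant size, and we call their locations \emph{cells}. The outer structure is designed to have two properties.
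\begin{enumerate}
\item Given a small set $S$, a typical vertex of $S$ lies in only $O(1)$ cells where $S$ is dense.
\item For every \emph{two} colors, the edges of these colors form components of bounded size.
\end{enumerate}
By the first property, ignoring the cells where $S$ is dense costs $O(d/k)$ edges per vertex of $S$. The rest of the loss is caused by pairs of edges with a common endpoint. Such a pair has at most two colors, so by the second property it lies in a component of bounded size. We can therefore search exhaustively for inner graphs that behave like random ones on all these components. Each pair of colors then costs $O(1)$ per vertex of $S$. The total loss is $O(d/k+k^2)$, and we take $k\approx d^{1/3}$.

The separation of dense and sparse cells is taken from~\cite{Gol23,CRT23}. Our product is a version of the tripartite line product~\cite{HMMP24} in which the inner graph varies from cell to cell. The new ingredient is the second property. In~\cite{HMMP24,HLMOZ25,HLMRZ25}, collisions between different inner graphs are bounded using eigenvalues of the outer graph, and this forces the inner degree to be a power of the cell size. For us the two quantities are unrelated.

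Both properties come from the matrix groups of Kaufman and Oppenheim~\cite{KO18}, used with one generating subgroup for each \emph{pair} of colors. The first is proved by an approximate form of Shearer's inequality~\cite{CGFS86}, which is also the source of the optimal cutoff.

\paragraph{What we do not prove.}
Random $d$-regular bipartite graphs expand small sets by a factor of $d-1-\epsilon$, for any fixed $\epsilon>0$. An explicit construction with this guarantee would be the ideal result, and it remains open. Section~\ref{subsec:limits} explains why our graphs do not provide one.

\section{Preliminaries}\label{sec:prelim}

We now define the outer object, the inner object, and their product. We also state the two existence lemmas that we need; they are proved in Sections~\ref{sec:outer} and~\ref{sec:inner}. A family of graphs is \emph{explicit} if the neighbors of a given vertex can be computed in time polylogarithmic in the number of vertices. Expectations of functions on a finite group are taken under the uniform distribution.

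\subsection{Outer groups}

A \emph{system} is a finite group $G$ together with subgroups $H_1,\dots,H_k$. A \emph{cell of color $i$} is a coset $gH_i$. Cells of different colors are regarded as different. For a function $f$ on $G$, let $M_if(g)$ be the average of $f$ over $gH_i$.

\begin{definition}[Spreading]
A system is \emph{$(\eta,\theta,h)$-spreading} if every $f:G\to[0,1]$ with $\E f\le\eta$ satisfies
\[
\sum_{i=1}^k\E\big[f\cdot\one\{M_if>\theta\}\big]\le h\cdot\E f .
\]
\end{definition}

\begin{definition}[Cover]
A system $(G;H_1,\dots,H_k)$ \emph{covers} a system $(\bar G;\bar H_1,\dots,\bar H_k)$ if there is a surjective homomorphism $\pi:G\to\bar G$ that maps each $H_i$ onto $\bar H_i$ and is injective on $\langle H_i,H_j\rangle$ for all $i,j$.
\end{definition}

\begin{lemma}[Explicit outer groups]\label{lem:outer}
For every $k\ge3$ and $\eta_0>0$, there are a system $\bar G$ with $k$ subgroups and an infinite family of systems covering $\bar G$, each of which is
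\[
\Big(\eta,\ 6\Lambda\eta,\ \frac{3\ln(1/\eta)}{\ln\Lambda}\Big)\text{-spreading}
\]
for all $\eta\ge\eta_0$ and $\Lambda\ge e$ with $6\Lambda\eta\le1$. The groups are $\SL_m(\F_p[\tau]/(\tau^n))$ for fixed $m,p$ and all $n\ge m$, and $\pi$ is reduction modulo $\tau^m$.
\end{lemma}

\subsection{Inner graphs}

A \emph{graph over} a system $G$ is a bipartite graph with sides $L=G\times V_L$ and $R=G\times V_R$, for finite label sets $V_L,V_R$. Its edges are colored by $[k]$, and an edge of color $i$ may join $(g,\lambda)$ to $(g',\lambda')$ only if $gH_i=g'H_i$. This cell of color $i$ is the \emph{cell of the edge}. For a cell $u$, write $L_u=u\times V_L$ and $R_u=u\times V_R$.

Fix $S\subseteq L$ and a threshold $\theta$. A cell $u$ is \emph{light} if $|S\cap L_u|\le\theta|L_u|$. An edge is \emph{light} if its left endpoint is in $S$ and its cell is light. For $I\subseteq[k]$, an \emph{$I$-collision} is a pair of distinct light edges that have colors in $I$ and share their right endpoint.

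\begin{definition}[Sparsity]
A graph over $G$ is \emph{$(I,\theta,t)$-sparse} if, for every $S\subseteq L$, every collection of pairwise edge-disjoint $I$-collisions has at most $t|S|$ members.
\end{definition}

We prescribe the colors at each vertex by a \emph{pattern}, which is a $d_2\times d_1$ matrix with entries in $[k]$. A graph over $G$ \emph{follows} the pattern if the following hold for some integer $B$:
\begin{itemize}
\item $V_L=[d_2]\times[B]$ and $V_R=[d_1]\times[B]$;
\item the multiset of colors at a left vertex with label $(a,b)$ is row $a$ of the pattern;
\item the multiset of colors at a right vertex with label $(a',b)$ is column $a'$ of the pattern.
\end{itemize}
Such a graph is $(d_1,d_2)$-regular. The pattern is \emph{row-balanced} if $k\le d_1$ and each color occurs $\lfloor d_1/k\rfloor$ or $\lceil d_1/k\rceil$ times in each row. \emph{Column-balanced} is defined in the same way with $d_2$. Let $b_I$ be the largest number of entries from $I$ in any one column.

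\begin{lemma}[Non-explicit inner graphs]\label{lem:inner}
Fix a system $\bar G$, a row-balanced pattern, $\Lambda\ge e$ and $\theta\in(0,1]$. There is a simple graph over $\bar G$ that follows the pattern and is $(I,\theta,t_I)$-sparse for every $I\subseteq[k]$ of size $1$ or $2$, where
\[
t_I=\frac{32\Lambda\theta\, b_I d_1}{k}+16+\frac{4\ln(1/\theta)}{\ln\Lambda}.
\]
If the pattern is also column-balanced and $\theta'\in(0,1]$, then the same graph can be required to satisfy this statement with the two sides exchanged and $\theta'$ in place of $\theta$.
\end{lemma}

\subsection{The product}

\begin{definition}[The product]
Suppose that $G$ covers $\bar G$ via $\pi$, and let $Y$ be a graph over $\bar G$. The graph $G\circ Y$ over $G$ has the same label sets as $Y$, and its edges are as follows. For each edge of $Y$ of color $i$, from $(\bar g,\lambda)$ to $(\bar g',\lambda')$, let $v$ be the unique element of $H_i$ with $\pi(v)=\bar g^{-1}\bar g'$. Then join $(g,\lambda)$ to $(gv,\lambda')$ by an edge of color $i$, for every $g\in\pi^{-1}(\bar g)$.
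\end{definition}

Each edge of $Y$ becomes a perfect matching between the fibers above its endpoints. Hence $G\circ Y$ follows the same pattern as $Y$, and it is simple if $Y$ is. The kernel of $\pi$ acts freely on $G\circ Y$ by left multiplication, with one vertex orbit for each vertex of $Y$. So, like the graphs of~\cite{HLMRZ25}, ours admit a free action with a bounded number of orbits.

\section{Lossless Expanders from Spreading Systems}\label{sec:main}

Section~\ref{subsec:comp} bounds the expansion of the product in terms of its two factors. In Section~\ref{subsec:inst} we choose the factors and deduce the theorems of the introduction. Section~\ref{subsec:limits} discusses how far the bounds are from optimal.

\subsection{Expansion of the product}\label{subsec:comp}

The next lemma splits the loss of the product into a term coming from the outer system and a term coming from the inner graph.

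\begin{lemma}\label{lem:comp}
Let $G$ be an $(\eta,\theta,h)$-spreading system that covers $\bar G$, and let $Y$ be a graph over $\bar G$ following a row-balanced pattern. Let $\cI$ be a family of subsets of $[k]$ of size $1$ or $2$, such that the colors of any two edges at a right vertex lie in a common member of $\cI$. Suppose that $Y$ is $(I,\theta,t_I)$-sparse for each $I\in\cI$. Then every left set $S$ of $G\circ Y$ with $|S|\le\eta|L|$ satisfies
\[
|\Gamma(S)|\ge\Big(d_1-\lceil d_1/k\rceil\,h-2\sum_{I\in\cI}t_I\Big)|S| .
\]
\end{lemma}

The main point is that sparsity for two colors passes from the small graph to the large one.

\begin{lemma}\label{lem:lift}
Suppose that $G$ covers $\bar G$ and that $|I|\le2$. If $Y$ is $(I,\theta,t)$-sparse, then so is $G\circ Y$.
\end{lemma}

\begin{proof}
Let $K=\langle H_i:i\in I\rangle$, and let $S$ be a left set of $G\circ Y$. The two edges of an $I$-collision share an endpoint, so both of their cells lie in one coset of $K$.

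Fix a coset $X=gK$, put $S_X=S\cap(X\times V_L)$, and let $\bar S_X$ be the image of $S_X$ in $Y$. The map $\pi$ is injective on $X$, and it sends each cell $u\subseteq X$ with color in $I$ onto a cell of the same color. Thus $S$ has the same density in $L_u$ as $\bar S_X$ has in $L_{\pi(u)}$. Moreover, distinct edges inside $X$ with colors in $I$ have distinct images in $Y$.

It follows that edge-disjoint $I$-collisions of $S$ inside $X$ map to edge-disjoint $I$-collisions of $\bar S_X$. There are at most $t|\bar S_X|=t|S_X|$ of these. Summing over the cosets $X$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:comp}]
Let $f(g)$ be the fraction of $\{g\}\times V_L$ that lies in $S$. Then $\E f=|S|/|L|\le\eta$, and the cell $gH_i$ is light exactly when $M_if(g)\le\theta$. By spreading, there are at most $h|S|$ pairs $(x,i)$ such that $x\in S$ and the cell of color $i$ at $x$ is not light. Each such pair accounts for at most $\lceil d_1/k\rceil$ edges. So there are at least $(d_1-\lceil d_1/k\rceil h)|S|$ light edges.

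At every right vertex, arrange the light edges in pairs, leaving at most one unpaired. Each pair is an $I$-collision for some $I\in\cI$, and the pairs are disjoint. By Lemma~\ref{lem:lift}, there are at most $\sum_{I\in\cI}t_I|S|$ pairs. The unpaired light edges have distinct right endpoints, all in $\Gamma(S)$, and counting them gives the bound.
\end{proof}

\subsection{Instantiation}\label{subsec:inst}

Combining Lemma~\ref{lem:comp} with Lemmas~\ref{lem:outer} and~\ref{lem:inner} gives the following trade-off between loss and cutoff.

\begin{theorem}\label{thm:general}
Let $d_1,d_2$ be positive integers with minimum $d$ and maximum $D$. Let $\Lambda\ge e$ and $0<\rho\le1/(6\Lambda)$, and put $\ell=\ln(D/\rho)/\ln\Lambda$.
\begin{enumerate}
\item If $d\ge27$, there is an explicit infinite family of simple $(d_1,d_2)$-regular graphs that are left $(\rho/d_2,1-\epsilon)$-expanders and right $(\rho/d_1,1-\epsilon)$-expanders, for
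\[
\epsilon=28\,\ell\,d^{-1/3}+768\,\Lambda^2\rho .
\]
\item If $d_1\ge9$, there is an explicit infinite family of simple $(d_1,d_2)$-regular left $(\rho/d_2,1-\epsilon)$-expanders, for
\[
\epsilon=48\,\ell\,d_1^{-1/2}+384\,\Lambda^2\rho .
\]
\end{enumerate}
\end{theorem}

\begin{proof}
For the first part, take $k=\lfloor d^{1/3}\rfloor$, let the $(a,a')$ entry of the pattern be $a+a'\bmod k$, and let $\cI$ consist of all $2$-subsets of $[k]$. This pattern is row-balanced and column-balanced. For the second part, take $k=\lfloor d_1^{1/2}\rfloor$, let the $(a,a')$ entry be $a'\bmod k$, and let $\cI$ consist of the singletons. This pattern is row-balanced and has constant columns. In both cases $k\ge3$, and $\cI$ is as required by Lemma~\ref{lem:comp}.

Apply Lemma~\ref{lem:outer} with $\eta_0=\rho/D$ to get $\bar G$ and its covers $G$. Put $\eta=\rho/d_2$ and $\theta=6\Lambda\eta\le1$. Let $Y$ be given by Lemma~\ref{lem:inner}, taking $\theta'=6\Lambda\rho/d_1$ in the first part. Our family consists of the graphs $G\circ Y$. The graph $Y$ does not depend on $G$ and can be found by exhaustive search. Computing a neighbor takes a table lookup and one matrix multiplication over $\F_p[\tau]/(\tau^n)$. Since $n=O(\log|G|)$, the family is explicit.

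We have $\ell\ge1$ and $\ln(1/\theta)\le\ln(1/\eta)\le\ell\ln\Lambda$. Hence $G$ is $(\eta,\theta,3\ell)$-spreading, and
\[
t_I\le\frac{192\Lambda^2\rho\,b_Id_1}{kd_2}+20\ell .
\]
Using $\lceil d_1/k\rceil\le2d_1/k$ in Lemma~\ref{lem:comp}, we find that $G\circ Y$ is a left $(\rho/d_2,1-\epsilon')$-expander with
\[
\epsilon'=\frac{6\ell}{k}+\frac{40\ell\,|\cI|}{d_1}+\frac{384\Lambda^2\rho}{kd_2}\sum_{I\in\cI}b_I .
\]

In the first part, $|\cI|\le k^2/2$, $b_I\le4d_2/k$, and $\frac34d^{1/3}\le k\le d^{1/3}$. Therefore $\epsilon'\le(8+20)\ell d^{-1/3}+768\Lambda^2\rho$. The same argument with the sides exchanged gives the right expansion. In the second part, $|\cI|=k$, $b_I=d_2$, and $\frac34d_1^{1/2}\le k\le d_1^{1/2}$. Therefore $\epsilon'\le(8+40)\ell d_1^{-1/2}+384\Lambda^2\rho$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main}, \ref{thm:cutoff} and~\ref{thm:onesided}]
We take $C=12000$. We may assume that the claimed expansion factor is positive, since otherwise disjoint unions of complete bipartite graphs will do. Then $d>C^3$ in the two-sided statements and $d_1>C^2$ in the one-sided ones. This ensures the hypotheses of Theorem~\ref{thm:general} for all the choices below.

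For Theorem~\ref{thm:main}, use the first part with $\rho=1/D$ and $\Lambda=D^{1/3}$. Then $\ell=6$, the error is at most $936d^{-1/3}$, and both cutoffs are at least $D^{-2}$. For its one-sided version, use the second part with $\rho=1/D$ and $\Lambda=D^{1/4}$. Then $\ell=8$ and the error is at most $768d_1^{-1/2}$.

For Theorem~\ref{thm:cutoff} and its one-sided version, use $\rho=\epsilon/C$ and $\Lambda=e$. Then $768\Lambda^2\rho\le\epsilon/2$. The lower bound on $\epsilon$ gives $1/\rho\le D$, so $\ell\le2\ln D$. The term involving $\ell$ is therefore also at most $\epsilon/2$.
\end{proof}

\subsection{Limits of the bounds}\label{subsec:limits}

The cutoff in Theorem~\ref{thm:cutoff} is optimal up to the constant. Indeed, let $S$ be a uniformly random left set of density $\delta$ in a simple $(d_1,d_2)$-regular graph with $d_2\ge3$. As the graph grows, the expectation of $|\Gamma(S)|/(d_1|S|)$ tends to
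\[
\frac{1-(1-\delta)^{d_2}}{\delta d_2}=\frac1{d_2}\sum_{j=0}^{d_2-1}(1-\delta)^j\le\frac{1+e^{-\delta d_2/3}}{2}.
\]
So expansion $1-\epsilon$ with $\epsilon\le1/4$ forces $\delta=O(\epsilon/d_2)$.

The exponent in Theorem~\ref{thm:main} is the true one for our graphs. Let $d_1=d_2=d$ and take $S=L_u$ for a cell $u$. At least $\lfloor d/k\rfloor|S|$ edges go from $S$ into $R_u$, which has size $|S|$. Hence $|\Gamma(S)|\le(d-\Omega(d^{2/3}))|S|$.

Finally, in any $d$-regular bipartite graph, the number of edges between $S\subseteq L$ and $T\subseteq R$ is at most $|T|+(d|S|-|\Gamma(S)|)$. Expansion $d-o(\sqrt d)$, even on one side, would thus give explicit graphs whose small sets induce average degree $o(\sqrt d)$. This is beyond what eigenvalues guarantee, and finding such graphs is posed as an open problem in~\cite{HLMRZ25}.

\section{Spreading Systems from Elementary Matrices}\label{sec:outer}

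This section proves Lemma~\ref{lem:outer}. Section~\ref{subsec:groups} defines the systems and checks the covering property. Section~\ref{subsec:proj} shows that their averaging operators almost commute, and Section~\ref{subsec:shearer} deduces spreading from this.

\subsection{The groups}\label{subsec:groups}

Let $m=\binom k2\ge3$, and fix a bijection between $\Z/m$ and the $2$-subsets of $[k]$. Let $p\ge4m^2$ be a prime large enough that
\[
\gamma:=18\,m^{3/2}p^{-1/2}\le\frac{\eta_0}{6m}.
\]
For $n\ge m$, let $G=\SL_m(\F_p[\tau]/(\tau^n))$, with rows and columns indexed by $\Z/m$. For $a\ne b$, write $e_{a,b}(r)$ for the identity matrix with $r$ added in position $(a,b)$. As in~\cite{KO18}, put
\[
U_a=\{e_{a,a+1}(c_0+c_1\tau):c_0,c_1\in\F_p\},\qquad G_A=\langle U_a:a\in A\rangle\quad(A\subseteq\Z/m).
\]
Our subgroups are $H_i=G_{A_i}$, where $A_i$ is the set of pairs that do not contain $i$. Thus \emph{each $a\in\Z/m$ is missing from exactly two of the sets $A_i$}. Let $\bar G$ be the system with $n=m$, and let $\pi:G\to\bar G$ be reduction modulo $\tau^m$.

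\begin{lemma}\label{lem:groups}
The subgroups $U_a$ generate $G$, and $G$ covers $\bar G$ via $\pi$.
\end{lemma}

\begin{proof}
For distinct $a,b,c$ we have $[e_{a,b}(r),e_{b,c}(r')]=e_{a,c}(rr')$, where $[u,v]=uvu^{-1}v^{-1}$. Taking $r'=1$ repeatedly, we obtain $e_{a,b}(c_0+c_1\tau)$ for all $a\ne b$. Taking $r'=\tau$ then raises the degree, so we obtain every $e_{a,b}(r)$. Over a local ring these matrices generate $\SL_m$, by Gaussian elimination. In particular, $\pi$ is onto. It also maps $H_i$ onto $\bar H_i$, since it maps generators to generators.

For $i\ne j$, the set $A_i\cup A_j$ omits the index $a=\{i,j\}$. Order the rows and columns as $a+1,a+2,\dots,a+m$. Consider the upper unitriangular matrices whose entries on the $r$-th diagonal above the main one have degree at most $r$, for every $r$. They form a group, which contains $U_b$ for all $b\ne a$ and hence contains $\langle H_i,H_j\rangle$. All entries in this group have degree less than $m$, so $\pi$ is injective on it.
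\end{proof}

\subsection{Almost commuting averages}\label{subsec:proj}

Let $G$ act on $\mathbb{C}^G$ by $(vf)(g)=f(gv)$, and use the norm $\|f\|^2=\E|f|^2$. Let $P_A$ be the average of the operators $v\in G_A$. It is the orthogonal projection onto the functions that are constant on each coset $gG_A$. Note that $M_i=P_{A_i}$ and $P_\emptyset=1$.

\begin{lemma}\label{lem:proj}
For all $A,A'\subseteq\Z/m$, we have $\|P_AP_{A'}-P_{A\cup A'}\|\le\gamma$.
\end{lemma}

Estimates of this type are known for high-dimensional expanders~\cite{DD19,GLL22}. We give a direct proof by the method of angles between subgroups~\cite{DJ02,EJ10}, starting with two indices. Write $P_a=P_{\{a\}}$, $Q_a=1-P_a$ and $\kappa=p^{-1/2}$.

\begin{lemma}\label{lem:angle}
For $a\ne b$, we have $\|P_aP_b-P_bP_a\|\le2\kappa$ and $Q_aQ_b+Q_bQ_a\succeq-\kappa(Q_a+Q_b)$.
\end{lemma}

\begin{proof}
The subgroups $U_a$ and $U_b$ commute unless $b=a\pm1$, and in that case they lie in a common $3\times3$ unitriangular group. Either way, the commutators $[u,v]$ with $u\in U_a$ and $v\in U_b$ generate a central subgroup of $\langle U_a,U_b\rangle$. Split $\mathbb{C}^G$ into the eigenspaces of this subgroup. They are orthogonal and preserved by $U_a$ and $U_b$, so we may work in one of them, with character $\chi$.

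On this space $uv=\chi([u,v])vu$, and $\chi([u,v])$ is multiplicative in each argument. Let $U'$ be the subgroup of those $v\in U_b$ with $\chi([u,v])=1$ for all $u\in U_a$. If $U'=U_b$, then $P_a$ and $P_b$ commute, and both claims are immediate.

Otherwise $U'$ has index at least $p$ in $U_b$. For all $u\in U_a$ and $v\in U_b$,
\[
P_avP_a=P_auvP_a=\chi([u,v])P_avP_a ,
\]
so $P_avP_a=0$ whenever $v\notin U'$. Averaging over $v$ gives $\|P_aP_bP_a\|\le1/p$, that is, $\|P_aP_b\|\le\kappa$. This proves the first claim.

It also gives $2|\langle P_af,P_bf\rangle|\le\kappa(\|P_af\|^2+\|P_bf\|^2)$ for all $f$ in the eigenspace. Hence $(P_a+P_b)^2\preceq(1+\kappa)(P_a+P_b)$, and so $P_a+P_b\preceq1+\kappa$. The operator $N=Q_a+Q_b$ therefore satisfies $N\succeq1-\kappa$, and $Q_aQ_b+Q_bQ_a=N^2-N\succeq-\kappa N$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:proj}]
We may assume that $A$ and $A'$ are non-empty. Let $\Delta=\sum_{a\in A}Q_a$. Lemma~\ref{lem:angle} gives $\Delta^2\succeq(1-m\kappa)\Delta\succeq\frac12\Delta$, so every nonzero eigenvalue of $\Delta$ is at least $\frac12$. The kernel of $\Delta$ is the image of $P_A$. Thus $1-P_A\preceq2\Delta$.

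Let $T$ be a product of at most $2m$ factors $P_a$ with $a\in A$, in which every $a\in A$ occurs. Moving an occurrence of $P_a$ to the far left, one swap at a time, shows that $\|Q_aT\|\le4m\kappa$ for each $a\in A$. Since $P_AT=P_A$, we get
\[
\|(T-P_A)f\|^2=\|(1-P_A)Tf\|^2\le2\sum_{a\in A}\|Q_aTf\|^2\le32m^3\kappa^2\|f\|^2 .
\]
So $\|T-P_A\|\le\gamma/3$. Now let $T_A=\prod_{a\in A}P_a$ and $T_{A'}=\prod_{a\in A'}P_a$, in any order. The operators $T_A$, $T_{A'}$ and $T_AT_{A'}$ are within $\gamma/3$ of $P_A$, $P_{A'}$ and $P_{A\cup A'}$, respectively. The triangle inequality finishes the proof.
\end{proof}

\subsection{Spreading}\label{subsec:shearer}

Fix $\eta\ge\eta_0$ and $f:G\to[0,1]$, and let $\delta=\E f$. We measure the concentration of $f$ by an entropy shifted by $\eta$. The shift keeps the error terms proportional to $\delta$, however small $\delta$ is. For $x,y\in[0,1]$, define
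\begin{align*}
\phi(x)&=(x+\eta)\ln(1+x/\eta)-x,\\
\Psi(x,y)&=\phi(x)-\phi(y)-\phi'(y)(x-y)=(x+\eta)\ln\frac{x+\eta}{y+\eta}-x+y .
\end{align*}
We have $0\le\phi(x)\le x\ln(1+1/\eta)$. The function $\Psi$ is non-negative, and it is jointly convex by the log-sum inequality. Since $\partial_y\Psi=(y-x)/(y+\eta)$,
\begin{equation}\label{eq:lip}
|\Psi(x,y)-\Psi(x,y')|\le|y-y'|\,(x+y+y')/\eta .
\end{equation}

Put $F(A)=\E\,\phi(P_Af)$. If $A\subseteq A'$, then on each coset of $G_{A'}$ the function $P_{A'}f$ is constant and $P_Af-P_{A'}f$ has mean zero. Consequently,
\begin{equation}\label{eq:chain}
F(A)-F(A')=\E\,\Psi(P_Af,P_{A'}f)\qquad(A\subseteq A').
\end{equation}
Also $P_{\Z/m}f$ is the constant $\delta$, by Lemma~\ref{lem:groups}. The following is our version of Shearer's inequality.

\begin{lemma}\label{lem:shearer}
$\sum_{i=1}^k\E\,\Psi(M_if,\delta)\le\big(2\ln(1+1/\eta)+1\big)\delta$.
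\end{lemma}

\begin{proof}
Number the elements of $\Z/m$ as $1,\dots,m$. Let $J_a=\{a,\dots,m\}$, with $J_{m+1}=\emptyset$. For any $A$, equation~\eqref{eq:chain} and telescoping give
\begin{equation}\label{eq:tele}
\E\,\Psi(P_Af,\delta)=F(A)-F(J_1)=\sum_{a\notin A}\big(F(A\cup J_{a+1})-F(A\cup J_a)\big).
\end{equation}

Fix $a\notin A$, and let $P=P_{A\cup J_{a+1}}$. We have $Pf=PP_{J_{a+1}}f$. By Lemma~\ref{lem:proj}, we also have $\|P_{A\cup J_a}f-PP_{J_a}f\|\le\gamma\|f\|$. Therefore
\begin{align*}
F(A\cup J_{a+1})-F(A\cup J_a)&=\E\,\Psi(Pf,P_{A\cup J_a}f)\\
&\le\E\,\Psi(PP_{J_{a+1}}f,PP_{J_a}f)+3\gamma\|f\|^2/\eta\\
&\le\E\,\Psi(P_{J_{a+1}}f,P_{J_a}f)+3\gamma\delta/\eta\\
&=F(J_{a+1})-F(J_a)+3\gamma\delta/\eta .
\end{align*}
The first inequality follows from~\eqref{eq:lip} and Cauchy--Schwarz. The second uses Jensen's inequality for the averaging operator $P$, together with $\|f\|^2\le\delta$.

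Now sum~\eqref{eq:tele} over $A=A_1,\dots,A_k$. Each index $a$ contributes exactly twice, so
\[
\sum_{i=1}^k\E\,\Psi(M_if,\delta)\le2\big(F(\emptyset)-F(J_1)\big)+\frac{6m\gamma\delta}{\eta}\le2\delta\ln(1+1/\eta)+\delta .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:outer}]
Given Lemma~\ref{lem:groups}, only spreading remains to be shown. Let $\theta=6\Lambda\eta\le1$, and suppose that $\delta\le\eta$. For $x>\theta$ we have $(x+\eta)/(\delta+\eta)\ge3\Lambda$, and so
\[
\Psi(x,\delta)\ge x\ln(3\Lambda)-x\ge x\ln\Lambda .
\]
The function $\one\{M_if>\theta\}$ is constant on the cells of color $i$. Hence
\[
\E\big[f\cdot\one\{M_if>\theta\}\big]=\E\big[M_if\cdot\one\{M_if>\theta\}\big]\le\frac{\E\,\Psi(M_if,\delta)}{\ln\Lambda}.
\]
Sum over $i$ and apply Lemma~\ref{lem:shearer}. Since $\eta\le1/(6e)<1/16$, we have $2\ln(1+1/\eta)+1\le3\ln(1/\eta)$, which gives the stated bound.
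\end{proof}

\section{Sparse Graphs from Random Matchings}\label{sec:inner}

It remains to prove Lemma~\ref{lem:inner}. We use a configuration model~\cite{Bol80} inside each cell. Section~\ref{subsec:coll} shows that the resulting graph is sparse with high probability. Section~\ref{subsec:simple} shows that it is simple with probability bounded away from zero. In this section $B\to\infty$, while the system $\bar G$, the pattern and all other parameters are fixed. Implied constants may depend on all of these.

Take $L=\bar G\times[d_2]\times[B]$ and $R=\bar G\times[d_1]\times[B]$, and give each vertex the colored half-edges prescribed by its row or column of the pattern. Let $u$ be a cell of color $i$. The sets $L_u$ and $R_u$ carry the same number $N_u$ of half-edges of color $i$, namely $|u|B$ times the number of entries of the pattern equal to $i$. Match these half-edges uniformly at random, independently for different cells, and call the resulting multigraph $Y$. By row-balance,
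\begin{equation}\label{eq:Nu}
B\le\lfloor d_1/k\rfloor\,|L_u|\le N_u\le\lceil d_1/k\rceil\,|L_u| .
\end{equation}

\subsection{Few collisions}\label{subsec:coll}

\begin{lemma}\label{lem:coll}
For each $I\subseteq[k]$ of size $1$ or $2$, the graph $Y$ is $(I,\theta,t_I)$-sparse with probability $1-O(1/B)$.
\end{lemma}

Only cells with colors in $I$ play a role in the proof. For $S\subseteq L$ and such a cell $u$, put $\sigma_u=|S\cap L_u|/|L_u|$. If $0<\sigma_u\le\theta$, give $u$ the weight
\[
z_u=\sqrt{\Lambda\theta/\sigma_u}\ge1 .
\]
A set has more possible positions in a cell where its density is low, and the weights compensate for this in the union bound. Define the weight of a collection of disjoint $I$-collisions to be the product, over all its edges, of the weight of the edge's cell. Let $\Xi_S$ be the total weight of all such collections, including the empty one.

\begin{lemma}\label{lem:moment}
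For every $S\subseteq L$, we have $\E\,\Xi_S\le e^{\mu|S|}$, where $\mu=8\Lambda\theta\,b_Id_1/k$.
\end{lemma}

\begin{proof}
Consider the right half-edges $w$ whose color is in $I$ and whose cell $u$ has $0<\sigma_u\le\theta$. For these, write $\sigma_w=\sigma_u$ and $z_w=z_u$. Call $\{w,w'\}$ a \emph{candidate} if $w$ and $w'$ are two such half-edges at the same vertex. A collection of disjoint $I$-collisions is the same thing as a set of disjoint candidates all of whose half-edges are matched into $S$.

We have $\lceil d_1/k\rceil\le2\lfloor d_1/k\rfloor$. So by~\eqref{eq:Nu}, at most a $2\sigma_u$ fraction of the left half-edges of the cell $u$ belong to $S$. Any $j$ given right half-edges of $u$ are therefore all matched into $S$ with probability at most $(2\sigma_u)^j$. As different cells are independent,
\[
\E\,\Xi_S\le\prod_{\{w,w'\}}\big(1+4\sigma_w\sigma_{w'}z_wz_{w'}\big)
\le\exp\Big(4\Lambda\theta\sum_{\{w,w'\}}\sqrt{\sigma_w\sigma_{w'}}\Big)
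\le\exp\Big(2\Lambda\theta\,b_I\sum_w\sigma_w\Big).
\]
Here $\{w,w'\}$ ranges over the candidates. The last step uses $2\sqrt{\sigma_w\sigma_{w'}}\le\sigma_w+\sigma_{w'}$ and the fact that each $w$ lies in at most $b_I$ candidates. Finally, each vertex of $S$ lies in at most two of the relevant cells, so~\eqref{eq:Nu} gives
\[
\sum_w\sigma_w\le\sum_uN_u\sigma_u\le\lceil d_1/k\rceil\sum_u|S\cap L_u|\le\frac{4d_1}{k}|S| .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:coll}]
Write $t=t_I=4\mu+16+4\ln(1/\theta)/\ln\Lambda$. Suppose that $Y$ is not $(I,\theta,t)$-sparse. Choose a smallest set $S$ that has a collection $W$ of more than $t|S|$ disjoint $I$-collisions. This set is non-empty.

Every $x\in S$ lies on more than $t$ edges of $W$. Otherwise we could delete $x$ and the at most $t$ collisions that involve it. Light cells stay light, so this would give a smaller example. Since $|I|\le2$, each $x\in S$ has a light cell $u(x)$ containing more than $t/2$ of these edges. All weights are at least $1$, and hence
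\begin{equation}\label{eq:event}
\Xi_S\ge\prod_{x\in S}z_{u(x)}^{t/2}=\prod_{x\in S}\Big(\frac{\Lambda\theta}{\sigma_{u(x)}}\Big)^{t/4}.
\end{equation}

We bound the probability of~\eqref{eq:event} for a fixed set $S$ of size $s\ge1$ and a fixed choice of light cells $u(x)$ with $x\in L_{u(x)}$. Since $|L_u|\ge B$, we have $\sigma_{u(x)}/\theta\le\xi_s:=\min\{1,s/(\theta B)\}$. Since $t/4\ge2$, it follows that $(\sigma_{u(x)}/\theta)^{t/4}\le\xi_s\sigma_{u(x)}/\theta$. Also $\frac t4\ln\Lambda\ge\mu+4+\ln(1/\theta)$. By Markov's inequality and Lemma~\ref{lem:moment}, the probability is at most
\begin{equation}\label{eq:prob}
\big(e^{\mu}\Lambda^{-t/4}\xi_s/\theta\big)^s\prod_{x\in S}\sigma_{u(x)}\le(e^{-4}\xi_s)^s\prod_{x\in S}\sigma_{u(x)} .
\end{equation}

Next we sum over $S$ and $u(\cdot)$. Let $r$ be the number of cells, which does not depend on $B$. For a given $s$, there are at most $(s+1)^{2r}$ possibilities for the numbers
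\[
s_u=|S\cap L_u|\qquad\text{and}\qquad m_u=|\{x\in S:u(x)=u\}| .
\]
Fix these numbers. The sets $\{x:u(x)=u\}\subseteq L_u$ determine both $S$ and $u(\cdot)$. So the products $\prod_x\sigma_{u(x)}$ add up to at most
\[
\prod_u\binom{|L_u|}{m_u}\Big(\frac{s_u}{|L_u|}\Big)^{m_u}\le\prod_u\frac{s_u^{m_u}}{m_u!}\le\prod_ue^{s_u}\le e^{2s}.
\]
Together with~\eqref{eq:prob}, this bounds the probability that $Y$ is not sparse by
\[
\sum_{s\ge1}(s+1)^{2r}e^{-2s}\xi_s^{\,s}\le\frac1{\theta B}\sum_{s\ge1}s(s+1)^{2r}e^{-2s}=O(1/B).\qedhere
\]
\end{proof}

\subsection{No parallel edges}\label{subsec:simple}

The last step is a standard switching argument, in the style of~\cite{MW90}.

\begin{lemma}\label{lem:simple}
The graph $Y$ is simple with probability $\Omega(1)$.
\end{lemma}

\begin{proof}
There are $O(B^2)$ ways to choose two half-edges at a left vertex and two at a right vertex. By~\eqref{eq:Nu}, they are matched to each other with probability $O(B^{-2})$. So the expected number of pairs of parallel edges is $O(1)$. Let $\mathcal C_j$ be the set of outcomes with at most $j$ such pairs. By Markov's inequality, $\mathcal C_{j_0}$ contains at least half of all outcomes for some constant $j_0$. It suffices to show that $|\mathcal C_j|=O(|\mathcal C_{j-1}|)$ for every $j\ge1$.

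Take an outcome in $\mathcal C_j\setminus\mathcal C_{j-1}$, and an edge $xy$ that is parallel to another edge. Its cell has at least $B-2d_1d_2$ edges $x'y'$ such that $x'$ is not adjacent to $y$ and $y'$ is not adjacent to $x$. For each of them, exchange half-edges so that $xy$ and $x'y'$ become $xy'$ and $x'y$. The new edges are not parallel to any edge, so the result lies in $\mathcal C_{j-1}$.

In the new outcome, $x$ and $y$ are still adjacent. The exchange can thus be undone by naming an edge $xy$, an edge at $x$, and an edge at $y$, which can be done in $O(B)$ ways. Hence $(B-2d_1d_2)\,|\mathcal C_j\setminus\mathcal C_{j-1}|\le O(B)\,|\mathcal C_{j-1}|$, as required.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:inner}]
The number of sets $I$ is constant. So for large $B$, Lemmas~\ref{lem:coll} and~\ref{lem:simple} show that with positive probability $Y$ is simple and has all the required sparsity properties. The random model treats the two sides in the same way. If the pattern is also column-balanced, then Lemma~\ref{lem:coll} applies with the sides exchanged, and this adds only $O(1/B)$ to the failure probability.
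\end{proof}

\end{document}
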